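# Idealistic equivalence relations versus Polish group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Borel equivalence relation is classwise Borel isomorphic to an orbit equivalence relation if and only if it is idealistic, meaning that its classes carry ccc σ-ideals that depend on the class in a Borel way, with parameters. For analytic relations we construct, in ZFC, an idealistic equivalence relation that is not even Borel reducible to an orbit equivalence relation.

## 1. Introduction

An *orbit equivalence relation* is one induced by a Borel action of a Polish group on a standard Borel space. Two equivalence relations are *classwise Borel isomorphic* if there are Borel reductions in both directions that induce mutually inverse maps on classes. For $A\subseteq Z\times X$ we write $A(z)=\{x:(z,x)\in A\}$.

An analytic equivalence relation $E$ on a standard Borel space $X$ is **idealistic** if every class $C$ carries a σ-ideal $I_C$, with $C\notin I_C$, such that the following hold.

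* **(ccc)** There is no uncountable family of pairwise disjoint Borel subsets of $C$ outside $I_C$.
* **(Bor)** For every standard Borel $Z$ and Borel $A\subseteq Z\times X$, the set $\{(z,x):A(z)\cap[x]_E\in I_{[x]_E}\}$ is Borel.

The notion comes from Kechris [K1] and Kechris–Louveau [KL]. Every orbit equivalence relation is idealistic: push the meager ideal of the group forward to each orbit. The converse is a long-standing problem.

> Is every idealistic equivalence relation Borel bireducible with an orbit equivalence relation?

This is Question 1.1 of Calderoni–Motto Ros [CM]. They also raise its restrictions to Borel relations and to analytic relations with Borel classes.

### Previous results

Idealistic Borel relations were known to reduce to orbit relations in several special cases:

* hypersmooth relations (Kechris–Louveau [KL]);
* countable unions of smooth relations (de Rancourt–Miller [dRM]);
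* coset relations of abelian Borel subgroups of Polish groups (Solecki [So]).

An idealistic relation that already reduces to a Borel orbit relation is classwise Borel isomorphic to one [CM]. Chen [Ch] obtained bireducibility when the classes carry suitably uniform Polish *topologies*, and asked whether ideals suffice.

In the negative direction, Becker constructed an idealistic analytic relation that, under analytic determinacy, is not an orbit relation. Under the same hypothesis it is not classwise Borel isomorphic to one [CM]. Köksal, Lichman and Solecki [KLS] removed the determinacy assumption. Becker's relation does, however, Borel reduce to isomorphism of countable groups, and the question remained open.

### New results

**Theorem A.** *A Borel equivalence relation is idealistic if and only if it is classwise Borel isomorphic to an orbit equivalence relation.*

**Theorem B.** *There is an idealistic analytic equivalence relation, with all classes Borel, that is not Borel reducible to any orbit equivalence relation.*

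Thus the answer is yes for Borel relations and no in general. Both theorems are proved in ZFC.

By Theorem A, a relation reduces to an idealistic Borel relation exactly when it reduces to a Borel orbit relation. The $E_1$ conjecture says that $E_1$ is the only obstruction to such a reduction, and it has been posed for both kinds of target (see [KL, dRM, CM]). These two forms are therefore equivalent. We do not prove that conjecture.

**On the definition.** Our notion is called *strongly ccc idealistic* in [dRM]. Condition (Bor) is often stated without parameters, that is, only for $Z=X$ and $z=x$, as in [CM, KLS]. Theorem B holds under either reading. Theorem A uses parameters, and its conclusion implies (Bor) with parameters.

In the parameter-free language, the hypothesis of Theorem A says that the product of $E$ with the one-class relation on $2^\omega$ is idealistic, since the second coordinate can carry the parameter. We do not know whether the two readings differ for Borel relations.

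### Outline

The "if" direction of Theorem A is immediate. Suppose $f$ reduces $E$ to an action of $G$ and has classwise inverse $r$. Push the meager ideal of $G$ forward under $g\mapsto r(g\cdot f(x))$.

For the other direction, §3 extracts from the ideals a substitute for a complete topology. A fusion argument (§4) then yields a separable pseudometric on each class (§5). In §6 we obtain an action of the homeomorphism group of the Hilbert cube. Theorem B is proved independently in §7.

## 2. Colorings

Call $\Gamma\subseteq Y^k$ **colorable** if some Borel map $Y\to\omega$ is constant on no tuple in $\Gamma$. Finite unions and Borel preimages of colorable sets are colorable. If $F$ is a Borel equivalence relation on $Y$, call $\Gamma\subseteq F$ **$F$-colorable** if $\Gamma\cap C^2$ is colorable for each class $C$. No uniformity in $C$ is required.

For $2\le k<\omega$, fix words $s_n\in k^n$ as in [Le], so that every finite word is extended by infinitely many $s_n$. Put
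$$\mathbb A_k=\{(s_n{}^\frown i^\frown t)_{i<k}: n\in\omega,\ t\in k^\omega\}.$$
We call its members *edges*. We use three standard facts.

* Every nonmeager Borel set contains an edge, so $\mathbb A_k$ is not colorable.
* The connected components of $\mathbb A_k$ are the classes of eventual equality, $E_0$.
* A Borel homomorphism from $E_0$ to a smooth relation sends a comeager set into one class.

We also use two theorems.

**Dichotomy** ([KST] for $k=2$; [Le, Theorem 1.4]). If $Y$ is Polish and $\Gamma\subseteq Y^k$ is analytic with no constant tuples, then either $\Gamma$ is colorable or there is a continuous homomorphism from $\mathbb A_k$ to $\Gamma$.

**Reflection** ([K2, §35.C]). If a property of sets is $\mathbf\Pi^1_1$ on $\mathbf\Sigma^1_1$, every analytic set with the property is contained in a Borel set with the property. We apply this only to properties of the form "contains no finite tuple from a given analytic family".

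**Lemma 2.1.** *If $F$ is a smooth Borel equivalence relation, every analytic $F$-colorable $\Gamma\subseteq F$ is colorable.*

*Proof.* Otherwise there is a continuous homomorphism from $\mathbb A_2$ to $\Gamma$. It is a homomorphism from $E_0$ to $F$, so it sends a comeager set into one class $C$. Pulling back a coloring of $\Gamma\cap C^2$ gives a nonmeager Borel set containing no edge, a contradiction. ∎

## 3. A tree of rectangular sets

In §§3–6, $E$ is an idealistic Borel equivalence relation on a Polish space $X$. A subset of a class $C$ is *null* if it lies in $I_C$, and *positive* otherwise. We give the set $E$ a Polish topology that refines its subspace topology and has the same Borel sets.

The next construction is modeled on the Weil topology and on Pettis's theorem. The role of Borel rectangles in recognizing open sets is emphasized in [Ch].

**Proposition 3.1.** *There are Borel sets $W_p\subseteq E$, for $p\in\omega^{<\omega}$, with the following properties.*

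* **(W1)** *$W_\emptyset=E$ and $W_p=\bigcup_nW_{p^\frown n}$.*
* **(W2)** *If $b\in\omega^\omega$ and $(x_n,y_n)\in W_{b|n}$ for all $n$, then $(x_n,y_n)$ converges in $X^2$ to a point of $E$.*
* **(W3)** *For every class $C$, the set $W_p\cap C^2$ is a countable union of Borel rectangles.*

*Proof.* For Borel $A,B\subseteq E$ put
$$A*B=\{(x,y)\in E: A(x)\cap B(y)\text{ is positive}\}.$$
This set is Borel by (Bor). Also $E*E=E$, and $*$ distributes over countable unions in each argument.

Fix a complete compatible metric on the space $E$, bounded by $1$. Choose Borel sets $A_\sigma\subseteq E$, for $\sigma\in\omega^{<\omega}$, of diameter at most $2^{-|\sigma|}$, with $A_\emptyset=E$ and $A_\sigma=\bigcup_nA_{\sigma^\frown n}$. Using a bijection $\omega\cong\omega^4$, regard each $p$ as a quadruple $(\sigma,\tau,\sigma',\tau')$ of words of length $|p|$. Set
$$W_p=(A_\sigma*A_\tau)*(A_{\sigma'}*A_{\tau'}).$$
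Distributivity gives (W1).

For (W2), write $b|n=(\sigma_n,\tau_n,\sigma_n',\tau_n')$. Positive sets are nonempty, so there are $m_n,g_n,g_n'$ with
$$(x_n,g_n)\in A_{\sigma_n},\quad (m_n,g_n)\in A_{\tau_n},\quad (y_n,g'_n)\in A_{\sigma'_n},\quad (m_n,g'_n)\in A_{\tau'_n}.$$
These four sequences are Cauchy in $E$, so they converge in $X^2$ to points of $E$. By transitivity, $\lim x_n\mathrel E\lim y_n$.

For (W3), fix $p$ and $C$. Put $V=A_\sigma*A_\tau$ and $V'=A_{\sigma'}*A_{\tau'}$. For $w=(x,y)\in C^2$ let $M(w)=V(x)\cap V'(y)$. Thus $w\in W_p$ exactly when $M(w)$ is positive.

*Claim. If $m_\alpha\in M(w_\alpha)$ for all $\alpha<\omega_1$, there are $\beta<\alpha$ with $m_\alpha\in M(w_\beta)$ and $m_\beta\in M(w_\alpha)$.*

Let $\mathbb P$ consist of the positive finite intersections of sets $A_\rho(x)$, with $\rho\in\omega^{<\omega}$ and $x\in C$. Code each by a finite list of pairs $(\rho,x)$, and order $\mathbb P$ by inclusion modulo $I_C$. Two conditions are compatible exactly when their intersection is positive. By (Bor), the domain, order and incompatibility relation are Borel. Moreover $\mathbb P$ is ccc, because an antichain of size $\aleph_1$ could be made disjoint by removing null Borel sets.

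By a theorem of Judah and Shelah [JS], a ccc forcing whose domain, order and incompatibility relation are analytic remains ccc in forcing extensions. In particular $\mathbb P\times\mathbb P$ is ccc. Write $w_\alpha=(x_\alpha,y_\alpha)$. Then two of the conditions
$$\big(A_\sigma(x_\alpha)\cap A_\tau(m_\alpha),\ A_{\sigma'}(y_\alpha)\cap A_{\tau'}(m_\alpha)\big)$$
are compatible. This proves the claim.

Let $N$ be the union of all null sets of the form $M(w)$. It is the union of countably many of them. Otherwise we could recursively choose null sets $M(w_\alpha)$ and points $m_\alpha\in M(w_\alpha)\setminus\bigcup_{\beta<\alpha}M(w_\beta)$ for $\alpha<\omega_1$, contrary to the claim. So $N$ is null.

Next, some countable $D\subseteq C\setminus N$ meets every positive $M(w)$. Otherwise we could recursively choose positive sets $M(w_\alpha)$ missing $\{m_\beta:\beta<\alpha\}$ and points $m_\alpha\in M(w_\alpha)\setminus N$, again contrary to the claim.

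Hence $M(w)$ is positive exactly when it meets $D$. Therefore
$$W_p\cap C^2=\bigcup_{m\in D}V^{-1}(m)\times V'^{-1}(m).\qquad∎$$

Let $\widehat E$ be the Borel equivalence relation on the space $E$ whose classes are the sets $C^2$. Define
$$\Gamma_p=\{((x,y),(x',y'))\in W_p\times W_p:\ x\mathrel Ex'\text{ and }(x,y')\notin W_p\}.$$
No two points of a rectangle contained in $W_p$ are $\Gamma_p$-related. So (W3) shows that **$\Gamma_p$ is $\widehat E$-colorable**.

## 4. Fusion

Identify $k^\omega$ with the group $(\mathbb Z/k)^\omega$. Let $\Delta$ be the subgroup of finitely supported elements, and let $\delta_m$ be the $m$-th unit vector. Differences inside absolute values are computed in the integers $\{0,\dots,k-1\}$. Let
$$\Lambda=\{(s_n{}^\frown i^\frown t,\ s_n{}^\frown j^\frown t): n\in\omega,\ t\in k^\omega,\ |i-j|=1\}$$
be the set of pairs of consecutive entries of edges of $\mathbb A_k$.

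Given a homomorphism $f:k^\omega\to X$ from $E_0$ to $E$, and $\gamma,\gamma'\in\Delta$, put
$$f_{\gamma,\gamma'}(t)=(f(t+\gamma),f(t+\gamma'))\in E,$$
$$\Lambda(\gamma,\gamma',p)=\{(t,t')\in\Lambda:(f_{\gamma,\gamma'}(t),f_{\gamma,\gamma'}(t'))\in\Gamma_p\}.$$

**Lemma 4.1.** *Suppose $f$ is continuous and every $\Lambda(\gamma,\gamma',p)$ is colorable. Then there is a continuous injective homomorphism $e$ from $\mathbb A_k$ to itself such that $f\circ e$ takes values in one $E$-class.*

*Proof.* Call sequences $u,v$ of equal length *adjacent* if $|u(l)-v(l)|\le1$ for all $l$. We construct:

* integers $m_0<m_1<\cdots$;
* nonmeager Borel sets $k^\omega=Z_0\supseteq Z_1\supseteq\cdots$;
* words $p(u,v)\in\omega^n$ for adjacent $u,v\in k^n$.

Write $\gamma_u=\sum_{l<n}u(l)\delta_{m_l}$ for $u\in k^n$, and $\eta_n=\gamma_{s_n}$. We require:

1. every element of $Z_{n+1}+\eta_n$ extends $s_{m_n}{}^\frown0$;
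2. $f_{\gamma_u,\gamma_v}(Z_n)\subseteq W_{p(u,v)}$ for adjacent $u,v\in k^n$;
3. $p(u^\frown i,v^\frown j)$ extends $p(u,v)$.

Condition 2 holds for $n=0$. Suppose stage $n$ is complete.

There are finitely many adjacent pairs $u,v\in k^n$. So there is a nonmeager Borel set $B\subseteq Z_n+\eta_n$ containing no pair from any of the sets
$$\Lambda(\gamma_u-\eta_n,\ \gamma_v-\eta_n,\ p(u,v)).$$
Choose $m_n$ larger than all previous $m_l$ so that $B$ is comeager in the cylinder of $s_{m_n}$. Let $Z$ consist of those $t$ such that $t+\eta_n$ extends $s_{m_n}{}^\frown0$ and $t+\eta_n+i\delta_{m_n}\in B$ for all $i<k$. This is a nonmeager Borel subset of $Z_n$.

Fix $t\in Z$ and adjacent $u,v\in k^n$. Put $t_i=t+i\delta_{m_n}$. Each $t_i$ lies in $Z_n$, so
$$w_i:=(f(t_i+\gamma_u),f(t_i+\gamma_v))\in W_{p(u,v)}.$$
All the $w_i$ lie in one $\widehat E$-class. If $|i-j|=1$, then $(t_i+\eta_n,t_j+\eta_n)\in\Lambda\cap B^2$, and hence $(w_i,w_j)\notin\Gamma_{p(u,v)}$. It follows that, whenever $|i-j|\le1$,
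$$f_{\gamma_{u^\frown i},\gamma_{v^\frown j}}(t)=(f(t_i+\gamma_u),f(t_j+\gamma_v))\in W_{p(u,v)}.$$
Using (W1) finitely many times, shrink $Z$ to a nonmeager Borel set $Z_{n+1}$ on which each of these pairs lies in a fixed $W_{p(u,v)^\frown r}$. This defines the new words and completes the construction.

By condition 1, all sequences $z_n\in Z_n$ converge to the same point $z$, and $z+\eta_n$ extends $s_{m_n}{}^\frown0$. Put
$$e(u)=z+\sum_nu(n)\delta_{m_n}.$$
This map is continuous and injective. It sends an edge $(s_n{}^\frown i^\frown t)_{i<k}$ to an edge of the form $(s_{m_n}{}^\frown i^\frown t')_{i<k}$.

If $u,v\in k^\omega$ are adjacent, then conditions 2 and 3, (W2) and continuity of $f$ give $f(e(u))\mathrel Ef(e(v))$. Finally, every $u$ is joined to $0$ by the successively adjacent sequences $\min(u,i)$, for $i<k$. So $f\circ e$ takes values in one class. ∎

## 5. Metrization

Write $L^{\circ n}$ for the $n$-fold composition of a relation $L$. Call $L\subseteq E$ **big** if it is Borel, reflexive and symmetric, and $E\setminus L$ is $E$-colorable. The last condition says that each class is a countable union of Borel sets $B$ with $B^2\subseteq L$.

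**Proposition 5.1.** *If $\Gamma\subseteq E$ is analytic and $E$-colorable, there is a big $L$ with $L^{\circ3}\cap\Gamma=\emptyset$.*

*Proof.* Let $H$ be the analytic set of $12$-tuples of points of $E$ of the form
$$\big((x_0,g_1),(x_1,g_1),(x_1,g_2),(x_2,g_2),\dots,(x_5,g_6),(x_6,g_6)\big),\qquad(x_0,x_6)\in\Gamma.$$
It has no constant tuples, since $\Gamma$ is irreflexive. We first show that $H$ is colorable.

Otherwise there is a continuous homomorphism $t\mapsto(f(t),g(t))$ from $\mathbb A_{12}$ to $H$. All points occurring in a tuple of $H$ are $E$-equivalent, so $f$ is a homomorphism from $E_0$ to $E$. Consider the smooth equivalence relations
$$S_f=\{(t,t'):f(t)=f(t')\},\qquad S_g=\{(t,t'):g(t)=g(t')\}.$$
Consecutive entries of a tuple in $H$ share a coordinate, so $\Lambda\subseteq S_f\cup S_g$.

Each $f_{\gamma,\gamma'}$ maps every class of $S_f$ or $S_g$ into a single $\widehat E$-class. Since $\Gamma_p$ is $\widehat E$-colorable, Lemma 2.1 shows that $\Lambda(\gamma,\gamma',p)\cap S_f$ and $\Lambda(\gamma,\gamma',p)\cap S_g$ are colorable. Hence so is $\Lambda(\gamma,\gamma',p)$.

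Lemma 4.1 now gives $e$ such that $f\circ e$ takes values in one class $C$. Composing $f\circ e$ with a coloring of $\Gamma\cap C^2$ gives different colors to the first and last entries of every edge of $\mathbb A_{12}$. This is impossible.

So let $c:E\to\omega$ color $H$. Let $i(x)$ be the least $i$ such that $\{g:c(x,g)=i\}$ is positive, and call this set $D(x)$. Define
$$x\mathrel Ry\iff x\mathrel Ey,\quad i(x)=i(y),\quad\text{and }D(x)\cap D(y)\text{ is positive}.$$
The relation $R$ is Borel, reflexive and symmetric. Also $R^{\circ6}\cap\Gamma=\emptyset$, since a pair in this intersection would give a monochromatic tuple in $H$.

By reflection there is a Borel $L'\supseteq R^{\circ2}$ with $L'^{\circ3}\cap\Gamma=\emptyset$. Put $L=L'\cap L'^{-1}\cap E$.

In each class $C$, take a maximal set of pairwise $R$-unrelated points. It is countable by (ccc). The Borel sets $R(x)$, for $x$ in this set, cover $C$ and satisfy $R(x)^2\subseteq L$. So $L$ is big. ∎

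A **separable pseudometric on $E$** is a Borel map $d:E\to[0,1]$ that restricts to a separable pseudometric on every class.

**Proposition 5.2.** *Given analytic $E$-colorable sets $\Theta_n\subseteq E$, there is a separable pseudometric $d$ on $E$ with $d\ge2^{-n-1}$ on $\Theta_n$ for all $n$.*

*Proof.* Put $L_0=E$. By Proposition 5.1, choose big sets $L_{n+1}$ with $L_{n+1}^{\circ3}$ disjoint from $\Theta_n\cup(E\setminus L_n)$. The sets $L_n$ decrease. We use the classical chain construction of a pseudometric, with reflection to keep it Borel.

For $P\subseteq E\times\mathbb Q_{>0}$, a *$P$-chain* is a sequence $x_0,\dots,x_r$ with weights $q_1,\dots,q_r$ such that, for each $i$, either $(x_{i-1},x_i,q_i)$ or $(x_i,x_{i-1},q_i)$ lies in $P$. Call $P$ *safe* if, for every $n$, each $P$-chain of total weight less than $2^{-n}$ has $L_n$-related endpoints.

The set $P_0=\bigcup_nL_n\times\{2^{-n}\}$ is safe, by induction on the number of links. Indeed, in a nonempty chain of weight less than $2^{-n}$, choose a link such that the parts before and after it each carry at most half the weight. The endpoints of these two parts are $L_{n+1}$-related by induction. The chosen link also lies in $L_{n+1}$. Now use $L_{n+1}^{\circ3}\subseteq L_n$.

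Let $\overline P$ be the set of $(x,y,q)$ such that a $P$-chain of total weight $q>0$ joins $x$ to $y$. If $P$ is Borel and safe, then $\overline P$ is analytic and safe. By reflection, choose safe Borel sets $P_{j+1}\supseteq\overline{P_j}$. Their union $P$ is Borel and safe, and $\overline P=P$.

Thus $d(x,y)=\inf\{q:(x,y,q)\in P\}$ is Borel and is a pseudometric on each class. It satisfies
$$\{d<2^{-n}\}\subseteq L_n\subseteq\{d\le2^{-n}\}.$$
The second inclusion and bigness give separability. The first gives the required lower bounds. ∎

We now choose the pseudometric used in the rest of the proof.

**Proposition 5.3.** *There is a separable pseudometric $d$ on $E$ with the following property. Let $F$ be a Borel equivalence relation on a standard Borel space $Y$, and let $\pi:Y\to X$ be a Borel homomorphism from $F$ to $E$. Suppose that*

* **(a)** *for every $\varepsilon>0$, the set $\{(y,y')\in F:d(\pi y,\pi y')\ge\varepsilon\}$ is colorable;*
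* **(b)** *for every $E$-class $C$, the restriction of $F$ to $\pi^{-1}(C)$ is smooth.*

*Then $F$ is smooth.*

*Proof.* The relation $\widehat E$ is idealistic: call $B\subseteq C^2$ null when $\{x:(x,x)\in B\}$ is null. Applying Proposition 5.1 to $\widehat E$, choose big sets $K_p\subseteq\widehat E$ with $K_p^{\circ3}\cap\Gamma_p=\emptyset$.

On $\{(w,z):w\in[z]_E^2\}$, equality of the last coordinate is a smooth equivalence relation. Lemma 2.1 therefore gives Borel $\omega$-valued maps $c_p$ on this set such that
$$c_p(w,z)=c_p(w',z)\implies w\mathrel{K_p}w'.$$
Define analytic subsets of $E$ by
$$\Theta_{p,j}=\{(z,z'):\exists(w,w')\in\Gamma_p\ \ c_p(w,z)=c_p(w',z')=j\}.$$

We check that $\Theta_{p,j}$ is $E$-colorable. Given a class $C$, cover $C^2$ by countably many Borel sets $B\subseteq C^2$ with $B^2\subseteq K_p$. Put
$$Z_B=\{z\in C:\exists v\in B\ \ c_p(v,z)=j\}.$$
Suppose $z,z'\in Z_B$, with witnesses $v,v'$, and $(z,z')\in\Theta_{p,j}$, with witnesses $w,w'$. Then $w\mathrel{K_p}v\mathrel{K_p}v'\mathrel{K_p}w'$, contradicting $(w,w')\in\Gamma_p$. So the analytic set $Z_B$ contains no pair from $\Theta_{p,j}$.

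By reflection, enlarge each $Z_B$ to a Borel set with the same property. Points of $C$ outside all these sets belong to no pair of $\Theta_{p,j}$. This gives the required coloring on $C$.

By Proposition 5.2, choose $d$ and numbers $\varepsilon_{p,j}>0$ with $d\ge\varepsilon_{p,j}$ on $\Theta_{p,j}$.

Suppose $F$ and $\pi$ satisfy (a) and (b), but $F$ is not smooth. Give $Y$ a compatible Polish topology making $\pi$ continuous. By the Harrington–Kechris–Louveau theorem [HKL], there is a continuous reduction $h:2^\omega\to Y$ of $E_0$ to $F$. Put $f=\pi\circ h$.

We verify the hypothesis of Lemma 4.1. Fix $\gamma,\gamma',p$, and let $b_j$ be a coloring given by (a) for $\varepsilon_{p,j}$. Color $t$ by
$$\big(j(t),\,b_{j(t)}(h(t))\big),\qquad\text{where } j(t)=c_p(f_{\gamma,\gamma'}(t),f(t)).$$
Suppose $(t,t')\in\Lambda$ and both points have the same color, with first coordinate $j$. Then $d(f(t),f(t'))<\varepsilon_{p,j}$. So $(f(t),f(t'))\notin\Theta_{p,j}$, and therefore $(f_{\gamma,\gamma'}(t),f_{\gamma,\gamma'}(t'))\notin\Gamma_p$. Thus $\Lambda(\gamma,\gamma',p)$ is colorable.

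Lemma 4.1 gives an injective $e$ such that $h\circ e$ is a homomorphism from $E_0$ to $F$ with values in one set $\pi^{-1}(C)$. By (b), it maps a comeager set into one $F$-class. Since $h$ is a reduction, $e$ maps that comeager set into one $E_0$-class, which is countable. This contradicts injectivity. ∎

## 6. Proof of Theorem A

Fix $d$ as in Proposition 5.3.

### Dense sequences

Let $X_0$ be the Borel set of points $x$ all of whose open $d$-balls in $[x]_E$ are positive. For a class $C$, put $C_0=C\cap X_0$. By separability, $C\setminus C_0$ is covered by countably many null balls, so it is null.

Apply Lemma 2.1 to equality of first coordinates on $E$. For each $l$ it gives a Borel partition $E=\bigsqcup_iD_{l,i}$ whose sections $D_{l,i}(x)$ have $d$-diameter at most $2^{-l}$.

The large-section uniformization theorem [K2, 18.6] applies by (Bor): a Borel subset of $E$ with all sections positive has a Borel uniformization. So we can choose, in a Borel way, a point of $D_{l,i}(x)\cap X_0$ when $D_{l,i}(x)$ is positive, and a point of $[x]_E\cap X_0$ otherwise.

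For every $l$, each positive ball in $[x]_E$ meets a positive set $D_{l,i}(x)$. We thus obtain Borel maps $y_n:X\to X_0$, for $n\ge1$, such that $\{y_n(x):n\ge1\}$ is a dense subset of $[x]_E\cap X_0$. For $x\in X_0$, also put $y_0(x)=x$.

### Embeddings into the Hilbert cube

Let $Q=[-1,2]^\omega$, and let $G$ be its Polish group of homeomorphisms. A closed set $A\subseteq Q$ is a *Z-set* if the identity is a uniform limit of continuous maps $Q\to Q\setminus A$. The Z-sets form a $G$-invariant $G_\delta$ subset of the hyperspace of $Q$. They include all compact subsets of $[0,1]^\omega$.

Anderson's theorem [An] says that **every homeomorphism between Z-sets extends to an element of $G$**. Its use to produce orbit relations goes back to Kechris and Solecki's treatment of homeomorphism of compacta.

For a class $C$, let $\mathcal K_C$ be the compact space of $1$-Lipschitz functions $C_0\to[0,1]$, with the topology of pointwise convergence. Each $x\in C_0$ gives an embedding onto a Z-set,
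$$j_x:\mathcal K_C\to Q,\qquad j_x(\varphi)=(\varphi(y_n(x)))_{n\ge0}.$$

Let $Y$ consist of all pairs $(x,\iota)$, where $x\in X_0$ and $\iota$ embeds $\mathcal K_{[x]}$ onto a Z-set of $Q$. Define
$$\pi(x,\iota)=x,\qquad(x,\iota)\mathrel F(x',\iota')\iff x\mathrel Ex'\text{ and }\iota=\iota',\qquad g(x,\iota)=(x,g\circ\iota).$$

We check that these objects are Borel. For equivalent $x,x'\in X_0$, put
$$T_{x,x'}=\{(j_x\varphi,j_{x'}\varphi):\varphi\in\mathcal K_{[x]}\}.$$
This compact set consists exactly of the pairs of $[0,1]$-valued sequences satisfying all the Lipschitz inequalities among the points $y_m(x)$ and $y_n(x')$. Hence $(x,x')\mapsto T_{x,x'}$ is Borel [K2, 28.8].

Code $(x,\iota)$ by $x$ and the compact set
$$R_{x,\iota}=\{(j_x\varphi,\iota\varphi):\varphi\in\mathcal K_{[x]}\}\subseteq Q^2.$$
The codes are the pairs $(x,R)$ for which $R$ is the graph of an injection from $j_x(\mathcal K_{[x]})$ onto a Z-set. This is a Borel condition, so $Y$ is standard Borel. The action of $G$ on codes is Borel.

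The set $R_{x',\iota}$ is obtained by composing the compact relations $T_{x',x}$ and $R_{x,\iota}$. Products, intersections and projections are Borel operations on compact sets. Therefore the map
$$((x,\iota),x')\mapsto(x',\iota),\qquad x'\in[x]_E\cap X_0,\tag{$*$}$$
is Borel. In particular $F$ is Borel.

### The relation $F$ is smooth

We verify the conditions of Proposition 5.3.

For (b), fix $x'\in C_0$. The map $(x,\iota)\mapsto(x',\iota)$ reduces $F$ on $\pi^{-1}(C)$ to equality.

For (a), fix $\varepsilon>0$ and a uniformly dense sequence $(\psi_n)$ in $C(Q,\mathbb R)$. Color $(x,\iota)$ by the least $n$ such that
$$|\psi_n(\iota\varphi)-\varphi(x)|<\varepsilon/2\quad\text{for all }\varphi\in\mathcal K_{[x]}.$$
Such an $n$ exists by the Tietze extension theorem. The coloring is Borel in the codes, because $\varphi(x)$ is coordinate $0$ of $j_x\varphi$.

If $(x,\iota)$ and $(x',\iota)$ have the same color, then $|\varphi(x)-\varphi(x')|<\varepsilon$ for all $\varphi$. Taking $\varphi=d(x,\cdot)$ gives $d(x,x')<\varepsilon$. So (a) holds, and $F$ is smooth.

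### The action

The map $\pi$ sends each $F$-class bijectively onto a set $C_0$, with inverse given uniformly by $(*)$. Transporting the ideals shows that $F$ is idealistic.

A smooth idealistic Borel equivalence relation has a Borel selector [K1, Theorem 2.4]. Let $s$ be one for $F$, and put $T=\{y\in Y:s(y)=y\}$. Since $G$ preserves $F$, the formula
$$g\cdot y=s(gy)$$
defines a Borel action of $G$ on the standard Borel space $T$.

Two points $(x,\iota),(x',\iota')\in T$ lie in the same orbit exactly when $x\mathrel Ex'$ and $g\circ\iota=\iota'$ for some $g\in G$. By Anderson's theorem, this is equivalent to $x\mathrel Ex'$. Consequently
$$\pi|_T:T\to X\qquad\text{and}\qquad x\mapsto s\big(y_1(x),j_{y_1(x)}\big)$$
are Borel reductions inducing mutually inverse maps on classes. This proves Theorem A. ∎

## 7. Proof of Theorem B

As in the work on Becker's example [CM, KLS], we use the fact that Borel sets of bounded rank cannot distinguish structures of high rank. The obstruction to reducibility is a weak form of Sami's bound on the complexity of an orbit [Sa], which we prove directly.

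Let $\mathrm{LO}$ be the Polish space of linear orders on $\omega$. For $M\in\mathrm{LO}$, let $M_{<a}$ be the initial segment below $a$. The set
$$\lambda(M)=\{\delta:\exists a\ M_{<a}\cong\omega^\delta\}$$
is a countable ordinal. For $1\le\beta<\omega_1$ fix $M_\beta\in\mathrm{LO}$ of type $\omega^\beta$, with $M_1$ the usual order. Then $\lambda(M_\beta)=\beta$.

For $t\in2^\omega$, let $\mathcal O^t$ be its hyperjump, and put $\theta(t)=\omega_1^{\mathcal O^t}$. This is the second $t$-admissible ordinal above $\omega$, and $\omega^{\theta(t)}=\theta(t)$. On $2^\omega\times\mathrm{LO}$ define
$$h(t,M)=\max\{\theta(t),\lambda(M)\},$$
$$(t,M)\mathrel E(t',M')\iff t=t'\text{ and }h(t,M)=h(t',M').$$

### The relation is analytic with Borel classes

We have $\alpha<\theta(t)$ exactly when at most one ordinal in $(\omega,\alpha]$ is $t$-admissible. This can be read off the constructible hierarchy over $t$ built along any well-order of type $\alpha$, and that hierarchy is unique up to isomorphism. So, for well-orders $M$, both "$M$ has type less than $\theta(t)$" and its negation are equivalent to analytic conditions on $(t,M)$.

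In particular, $\{t:\theta(t)\le\beta\}$ is Borel for each countable $\beta$. So is $\{M:\lambda(M)\le\beta\}$, since it says that no $M_{<a}$ has type $\omega^\beta$. Hence the level sets of $h$ and the classes of $E$ are Borel.

The condition $\lambda(M)\le\theta(t)$ is analytic. It says that each $M_{<a}$ is either ill-founded or of type less than $\theta(t)$.

Being a well-order whose type is a power of $\omega$ is coanalytic. It means being a nonempty well-order in which no nonempty final segment embeds into a proper initial segment. Thus $\lambda(M)\le\lambda(M')$ is analytic, since it says that every $M_{<a}$ of this kind is isomorphic to some $M'_{<b}$.

Finally, $h(t,M)=h(t,M')$ holds exactly when $\lambda(M)=\lambda(M')$ or both are at most $\theta(t)$. So $E$ is analytic.

### The relation is idealistic

The class with first coordinate $t$ and $h$-value $\beta$ contains $(t,gM_\beta)$ for every permutation $g\in S_\infty$. Call a subset $B$ of this class null if
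$$\{g\in S_\infty:(t,gM_\beta)\in B\}$$
is meager. This is a proper σ-ideal satisfying (ccc).

To check (Bor), let $A\subseteq Z\times2^\omega\times\mathrm{LO}$ be Borel, with $Z$ Polish. By [K2, 16.1], the set
$$A^\circ=\{(z,t,M):\{g:(z,t,gM)\in A\}\text{ is meager}\}$$
is Borel, say $\mathbf\Pi^0_\xi$. Its sections $A^\circ(z,t)$ are isomorphism invariant. By Vaught's theorem [Va], each is defined by an infinitary $\Pi_\xi$ sentence.

The classical back-and-forth analysis of ordinals [AK, §15.3] gives a countable $\eta\ge1$, depending only on $\xi$, such that all the orders $\omega^\beta$ with $\eta\le\beta<\omega_1$ satisfy the same $\Pi_\xi$ sentences. Therefore
$$A(z)\cap[(t,M)]_E\text{ is null}\iff(z,t,M_{\min\{h(t,M),\eta\}})\in A^\circ.$$
The function $\min\{h,\eta\}$ has countable range and Borel level sets. So this condition is Borel, which proves (Bor).

### There is no reduction to an orbit relation

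Suppose $f$ is a Borel reduction of $E$ to the orbit relation of a Polish group $G$ acting on $Y$. By [BK, Theorem 5.2.1], we may assume that $Y$ is Polish and the action is continuous.

Code a closed subset of $G$ by the set of indices of the basic open sets that it meets. There is a Borel set $S\subseteq2^\omega\times G$ such that, whenever $r$ codes a closed subgroup $H$, the section $S(r)$ meets each left coset of $H$ exactly once. Indeed, fix a Borel choice function on nonempty closed sets [K2, 12.13], and put $g\in S(r)$ when $g$ is the point chosen from $gH$.

Choose $t$ so that $G$ and $Y$ are recursively presented relative to $t$, and the action, $f$ and $S$ are $\Delta^1_1(t)$. Then $y=f(t,M_1)$ is a $\Delta^1_1(t)$ point. The code $r$ of its stabilizer is a $\Sigma^1_1(t)$ subset of $\omega$, so it is recursive in $\mathcal O^t$.

The orbit $Gy$ is the injective image of $S(r)$ under $g\mapsto gy$. By the effective Lusin–Souslin theorem [Mo, 4D.7], it is $\Delta^1_1(\mathcal O^t)$. Hence the nonempty set
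$$\{M:\lambda(M)>\theta(t)\}=\{M:f(t,M)\notin Gy\}$$
is $\Delta^1_1(\mathcal O^t)$. By Gandy's basis theorem it contains an $M$ with
$$\omega_1^M\le\omega_1^{\mathcal O^t}=\theta(t).$$

But $\lambda(M)>\theta(t)$ means that some $M_{<a}$ has type $\omega^{\theta(t)}=\theta(t)$. This segment is recursive in $M$, so $\omega_1^M>\theta(t)$. This contradiction proves Theorem B. ∎
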